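\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sc}{\mathscr{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Rt}{\widetilde{\mathcal{R}}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\inte}{\mathrm{int}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
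\theoremstyle{remark}
\newtheorem{setup}[thm]{Setup}
\newtheorem{claim}{Claim}

\title{Nowhere density of Tate loci in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The Tate locus of an $\ell$-adic local system on a variety $S$ over a global field is the set of algebraic points whose Galois image is not open in the monodromy group. For a geometrically semisimple local system in characteristic $p$, we prove that the Tate locus is nowhere dense in $S(\C_v)$ at every place $v$. The points may have any degree and any reduction. Maulik--Poonen and Christensen proved nowhere density for the jumping locus of the Picard number; our theorem applies to Tate classes of every codimension. We also prove that, on a smooth variety over a finite field, a subvariety has open monodromy as soon as one of its tangent vectors lies outside a fixed proper closed cone. Crystalline companions and the minimal slope theorem are the main external inputs.
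\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a finite field of characteristic $p$, let $C$ be a smooth connected $k$-curve with function field $K$, and let $\Sc$ be a connected smooth $C$-scheme with generic fiber $S$. Let $\rho$ be an $\ell$-adic representation of $\pi_1(\Sc)$, with $\ell\neq p$. Its \emph{Tate locus} $E(\rho)$, also called the exceptional or degeneration locus, is the set of $x\in S(\ov K)$ for which the image of the absolute Galois group of $K(x)$ is not open in the image of $\rho$. Our main result is the following (see Section \ref{sec:notation} for conventions).

\begin{thm}\label{thm:main}
Suppose that $\rho$ is geometrically semisimple, and let $v$ be any place of $K$.
\begin{enumerate}[(a)]
\item The set $E(\rho)$ is nowhere dense in $S(\C_v)$.
\item For each finite extension $L$ of $K_v$, the closure of $E(\rho)\cap S(L)$ in $S(L)$ has measure zero. In particular it is nowhere dense.
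\end{enumerate}
\end{thm}

The Tate locus is the $\ell$-adic counterpart of the Hodge locus, and it is expected to be sparse; see Cadoret \cite{Cad} for conjectures over number fields. Serre \cite[\S10.6]{Ser} showed that its rational points form a thin set. On curves, under a hypothesis on the monodromy, Cadoret and Tamagawa \cite{CT} proved that it has finitely many points of bounded degree in characteristic $0$, and Ambrosi \cite{Amb1} proved that it has finitely many rational points in characteristic $p$. These results bound the degree of the points.

The closest earlier results with no bound on the degree concern divisors. Maulik and Poonen \cite{MP} proved that the jumping locus of the Picard number is $p$-adically nowhere dense in a family with good reduction. Their extension to higher codimension assumes a $p$-adic variational Hodge conjecture. Christensen \cite{Chr} proved the theorem for divisors in characteristic $p$, over any algebraically closed constant field, for points that are integral on a suitable dense open subset of $\Sc$. Both proofs use a Lefschetz $(1,1)$ theorem. We use their technique of replacing a countable set of classes by a compact set of $p$-adic classes, but we do not deform any cycles, and $\rho$ need not come from geometry.

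Part (b) is deduced from a criterion for open monodromy which involves only one tangent vector.

\begin{thm}\label{thm:tangent}
Let $\Sc$ be a smooth connected variety of positive dimension over a finite field $k$, and let $\rho$ be a geometrically semisimple $\ell$-adic representation of $\pi_1(\Sc)$. There is a closed cone $\Theta\subsetneq T\Sc$ with the following property. If $g\colon Z\to\Sc$ is a morphism from a smooth connected $k$-variety and $dg(TZ)\not\subseteq\Theta$, then $\rho(\pi_1(Z))$ is open in $\rho(\pi_1(\Sc))$.
\end{thm}

In Section \ref{sec:reductions} we reduce both theorems to statements about $F$-isocrystals. These hold over any perfect field and need no semisimplicity.

\begin{setup}\label{set}
Let $k$ be a perfect field of characteristic $p$ and $\Sc$ a smooth connected $k$-variety. Let $\M$ be an overconvergent $F$-isocrystal on $\Sc$ such that every nonzero overconvergent sub-$F$-isocrystal has a negative slope at the generic point.
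\end{setup}

A \emph{Tate section} of $\M$ at a field-valued point is a horizontal section of the pullback that is fixed by Frobenius (Definition \ref{def:tate}).

\begin{thm}\label{thm:iso}
In Setup \ref{set}, suppose that $\Sc$ is smooth over a smooth connected curve with function field $K$, and let $S$ be the generic fiber. Let $v$ be a place of $K/k$ with uniformizer $t$. Let $E(\M)\subseteq S(\C_v)$ be the set of points at which $\M$ has a nonzero Tate section over some finite extension of $\ov k((t))$. Then $E(\M)$ is nowhere dense.
\end{thm}

Theorem \ref{thm:iso} is proved in Section \ref{sec:dense}. It depends on the next theorem, which is proved in Section \ref{sec:cone}.

\begin{thm}\label{thm:cone}
In Setup \ref{set}, there is a closed cone $\Theta\subsetneq T\Sc$ with the following property. Let $\Omega$ be a field with a finite $p$-basis, and suppose that $\M$ has a nonzero Tate section at $g\colon\Spec\Omega\to\Sc$. Then $dg(\partial)\in\Theta(\Omega)$ for every derivation $\partial$ of $\Omega$.
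\end{thm}

For algebraic cycles we obtain the following.

\begin{cor}
In the setting of Theorem \ref{thm:main}, let $X\to\Sc$ be smooth and projective. For all $x\in S(\ov K)$ outside a nowhere dense subset of $S(\C_v)$, and for all $m$ and $i$, every Tate class in $H^{2i}(X_x^m,\Q_\ell(i))$ is the specialization of a Tate class on the geometric generic fiber. In particular, this holds for the class of every algebraic cycle on $X_x^m$.
\end{cor}

\begin{proof}
Let $\rho$ be the sum of $\Q_\ell(1)$ and the cohomology of the fibers. It is geometrically semisimple by \cite[3.4.1]{Del}. A Tate class at $x$ is fixed by an open subgroup of the Galois group of $K(x)$. If $x\notin E(\rho)$, it is therefore fixed by an open subgroup of $\pi_1(\Sc)$.
\end{proof}

\subsection{Counterexamples to stronger statements}

Let $Y=\mathbb P^1-\{0,1,\infty\}$ carry the Legendre family, and let $\rho$ be the sum of the two Tate modules on $Y\times Y$.

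In odd characteristic the curves with parameters $\lambda$ and $\lambda^{p^m}$ are isogenous. Thus even the $K$-rational points of $E(\rho)$ are Zariski dense, and Theorem \ref{thm:main} fails for the Zariski topology.

In characteristic $0$, consider the modular curves $\tau_2=\gamma\tau_1$ with $\gamma\in\mathrm{GL}_2^+(\Q)$. None has open monodromy. Their algebraic points are dense in $(Y\times Y)(\C)$, so Theorem \ref{thm:main} has no archimedean analogue. Their tangent directions are dense in the real hypersurface $|d\tau_1|/\operatorname{Im}\tau_1=|d\tau_2|/\operatorname{Im}\tau_2$ of the projectivized tangent bundle, and so are Zariski dense. Thus Theorem \ref{thm:tangent} is false over $\C$.

\section{Notation and conventions}\label{sec:notation}

Smooth schemes are separated and of finite type. An $\ell$-adic representation is a continuous representation on a finite-dimensional $\Q_\ell$-vector space. The \emph{geometric} fundamental group of a connected $k$-variety is the kernel of the map from $\pi_1$ to $\Gal(\ov k/k)$. A representation is \emph{geometrically semisimple} if its restriction to this kernel is semisimple.

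We write $\C_v$ for the completion of an algebraic closure of $K_v$, and fix an embedding $\ov K\subseteq\C_v$. A \emph{cone} in the tangent bundle $T\Sc$ is a subset stable under scaling. A point $g\in\Sc(\Omega)$ and a derivation $\partial$ of $\Omega$ give a tangent vector $dg(\partial)\in T\Sc(\Omega)$.

Frobenius lifts on rings are written $\sigma$, Frobenius maps on modules are written $\phi$, and $[c]$ is a Teichm\"uller lift. The norm of a vector or matrix is the largest norm of an entry.

\section{Background}

\subsection{$F$-isocrystals}\label{sec:isoc}

We refer to \cite{KedNotes} for the general theory. Let $U=\Spec R$ be smooth over a perfect field $k$, with \'etale coordinates $x_i$. Let $R^\dagger\subseteq\wh R$ be its weakly complete and $p$-adically complete lifts, with $\sigma(x_i)=x_i^p$. This ring extension is faithfully flat. An overconvergent (resp.\ convergent) $F$-isocrystal on $U$ is a finite projective module $M$ over $R^\dagger[1/p]$ (resp.\ $\wh R[1/p]$) with an integrable connection $\nabla$ and a horizontal Frobenius structure $\phi$. If $g_1,g_2\colon\wh R\to B$ are maps to a $p$-adically complete flat $W(k)$-algebra that agree modulo $p$, there is a \emph{Taylor isomorphism}
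\begin{equation}\label{eq:taylor}
T\colon M\otimes_{g_1}B\to M\otimes_{g_2}B,\qquad e\otimes1\mapsto\sum_I\nabla^Ie\otimes\frac{h^I}{I!},\qquad h_i=g_1(x_i)-g_2(x_i).
\end{equation}

\begin{defi}\label{def:tate}
Let $\Omega$ be a field with a finite $p$-basis and $g\in U(\Omega)$. Choose a Cohen ring $\O_\Omega$ with a Frobenius lift, and a lift $\wh R\to\O_\Omega$ of $g$. The pullback $M\otimes\O_\Omega$ has a connection and, by \eqref{eq:taylor}, a Frobenius structure. A \emph{Tate section} at $g$ is an element $b$ of it with $\nabla b=0$ and $\phi b=b$.
\end{defi}

By the Taylor isomorphisms, the space of Tate sections does not depend on the choices, and it maps injectively under extension of $\Omega$. For perfect $\Omega$ it is $(M\otimes W(\Omega))^{\phi=1}$.

The slopes of $\M$ are constant on a dense open subset. There the convergent $F$-isocrystal has a slope filtration, with the smaller slopes as subobjects, and this filtration splits over the perfection (\cite[\S\S2.5--2.6]{Katz}, \cite[\S4]{KedNotes}). We group the graded pieces into $\M^-$, $\M^0$ and $\M^+$, according to the sign of the slope. Unit-root $F$-isocrystals, such as $\M^0$, are equivalent to $p$-adic representations of the fundamental group \cite{CrewRep}.

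Call a dense affine open $U\subseteq\Sc$ \emph{small} if it has \'etale coordinates, the slopes are constant on it, the objects $\M$, $\M^-$, $\M^+$ come from crystals in free modules, and $\M^0$ comes from a unit-root $F$-crystal in free modules. Small opens exist, because a convergent $F$-isocrystal comes from a $p$-torsion-free coherent crystal, and such a crystal is generically free.

We need the following form of the minimal slope theorem.

\begin{thm}[{D'Addezio \cite[Theorem 1.2.2]{DA}}]\label{thm:ms}
Let $\M$ be an overconvergent $F$-isocrystal with constant slopes on a smooth variety over a perfect field. Let $\mathcal N$ be a nonzero convergent sub-$F$-isocrystal, and let $\ov{\mathcal N}$ be the smallest overconvergent sub-$F$-isocrystal containing it. Then the slope filtrations of $\mathcal N$ and $\ov{\mathcal N}$ have the same first step.
\end{thm}

\begin{cor}\label{cor:ms}
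In Setup \ref{set}, if $U$ is small, then $\M|_U$ has no nonzero unit-root convergent subobject.
\end{cor}

\begin{proof}
Otherwise $\M|_U$ has a nonzero overconvergent subobject with smallest slope $0$. This extends to a subobject of $\M$ by \cite[Proposition 5.3.1]{KedSS}, contrary to Setup \ref{set}.
\end{proof}

\subsection{Companions}

In this subsection $k$ is finite. The next theorem combines work of L.~Lafforgue, Deligne, Abe and Kedlaya.

\begin{thm}[{\cite[Theorem 0.1.1]{KedComp}}]\label{thm:comp}
Let $\mathcal W$ be an irreducible lisse $\ov\Q_\ell$-sheaf with determinant of finite order on a smooth $k$-variety. Then $\mathcal W$ is pure of weight $0$. Its Frobenius characteristic polynomials at closed points have coefficients in one number field $F$, and their roots are units at all finite places not above $p$. For each place of $F$ above $p$ there is a \emph{companion}: an irreducible overconvergent $F$-isocrystal with $\ov\Q_p$-coefficients having the same characteristic polynomials.
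\end{thm}

A companion is an overconvergent $F$-isocrystal with an action of a finite extension of $\Q_p$. If we forget this action, we get a direct sum of copies of one irreducible object, because the action preserves the isotypic components of the socle. So all of its nonzero overconvergent subobjects have the same set of generic slopes.

\begin{lem}\label{lem:transfer}
Let $\mathcal W$ be a lisse sheaf, pure of weight $0$, on a smooth connected $k$-curve $Z$. Let $\M$ be an overconvergent $F$-isocrystal with $\ov\Q_p$-coefficients and the same characteristic polynomials. If $\mathcal W$ has a nonzero global section, then $\M$ has a nonzero Tate section at the generic point of $Z$.
\end{lem}

\begin{proof}
We may assume that $Z$ is affine and geometrically connected. Put $q=\#k$. In both \'etale and rigid cohomology, $H^1_c$ of the dual coefficient object has weights at most $1$, and $H^2_c$ of the dual is $(H^0)^\vee(-1)$ \cite{Del,CrewFin,KedWeil}. By the trace formula, the multiplicity of $1$ as an eigenvalue of the $q$-Frobenius on $H^0$ is the order of the pole of the dual $L$-function at $1/q$. The two $L$-functions agree. So $\M$ has a nonzero horizontal section fixed by the $q$-Frobenius, and by Hilbert's Theorem 90 it has one fixed by $\phi$.
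\end{proof}

\subsection{Robba rings}\label{sec:robba}

Let $W=W(\ov k)$, and view $\C_v$ as a completed algebraic closure of $\ov k((t))$, with $|t|=1/p$. For the facts in the next two paragraphs see \cite[\S2]{KedSlope} and \cite[\S\S4--5]{KL}.

Let $\Rt^{\inte}\subseteq W(\C_v)$ consist of the sums $f=\sum_jp^j[c_j]$ with $p^{-j}|c_j|^{r_0}\to0$ for some $r_0>0$. For $0<r\le r_0$ put $|f|_r=\max_jp^{-j}|c_j|^r$. Inverting $p$, completing for these norms, and taking the union over $r_0$ gives the extended Robba ring $\Rt$. The norms are multiplicative, $\log|f|_r$ is convex in $r$, and
\[|\sigma f|_r=|f|_{pr}.\]
We call $f$ \emph{bounded} if $|f|_r$ stays bounded as $r\to0$. This is equivalent to $f\in\Rt^{\inte}[1/p]$, and then $|f|_r$ tends to the $p$-adic norm $|f|_0$.

The usual Robba ring $\R$ over $W[1/p]$ embeds isometrically in $\Rt$ by $t\mapsto[t]$. Its integral subring $\R^{\inte}$ is a henselian discrete valuation ring with residue field $\ov k((t))$. A finite separable extension $L\subseteq\C_v$ of $\ov k((t))$ gives an unramified extension $\R_L^{\inte}\subseteq\Rt^{\inte}$, and we put $\R_L=\R_L^{\inte}\otimes_{\R^{\inte}}\R\subseteq\Rt$. A general finite extension has the form $L=L_1^{1/p^m}$ with $L_1$ separable, and we put $\R_L=\sigma^{-m}\R_{L_1}$, and likewise for $\R_L^{\inte}$. In all cases $\R_L$ is the Robba ring in a lift $s$ of a uniformizer of $L$, and for small $r$ the norm $|\cdot|_r$ is a Gauss norm in $s$.

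We will use Kedlaya's local full faithfulness theorem \cite[Theorem 5.1]{KedFF}: for a $(\phi,\nabla)$-module over $\R_L^{\inte}[1/p]$, every horizontal $\phi$-fixed vector over the $p$-adic completion is already defined over $\R_L^{\inte}[1/p]$.

We also need a version with parameters $z=(z_1,\dots,z_n)$. Let $\A$ be the ring of series $f=\sum_{i\in\Z}\sum_{I\geq0}a_{i,I}t^iz^I$ over $W[1/p]$ such that, for all small $r>0$, we have $|a_{i,I}|p^{-ir}\to0$ as $|i|+|I|\to\infty$. Put $|f|_r=\sup|a_{i,I}|p^{-ir}$, allowing $r=0$. Let $\sigma(t)=t^p$ and $\sigma(z_j)=z_j^p$. The subring $\A^{\inte}$ defined by $|f|_0\le1$ satisfies
\[\A^{\inte}/p=\ov k[z]((t))=\ov k((t))\langle z\rangle.\]
By convexity, each $f\in\A^{\inte}$ satisfies
\begin{equation}\label{eq:convex}
|f|_r\le p^{cr}\quad\text{for some $c\geq 0$ and all small $r\geq 0$.}
\end{equation}
It follows that Newton's iteration converges in $\A^{\inte}$, and so does any overconvergent power series in finitely many of its elements. Therefore, if $R$ has \'etale coordinates, a $\ov k$-map $R\to\A^{\inte}/p$ has a unique lift $R^\dagger\to\A^{\inte}$ with prescribed values on the coordinates.

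For $L$ finite and separable over $\ov k((t))$, put $\A_L=\R_L^{\inte}\otimes_{\R^{\inte}}\A$. Its elements are series $f=\sum f_Iz^I$ with $f_I\in\R_L$, and we put $|f|_r=\max|f_I|_r$. For $\zeta\in\O_{\C_v}^n$, with reduction $\ov\zeta\in\ov k^n$, the evaluation $f\mapsto f([\zeta])\in\Rt$ commutes with $\sigma$ and does not increase norms.

\begin{lem}\label{lem:gauss}
Let $f\in\A_L$ converge for $0<r\le r_0$.
\begin{enumerate}[(a)]
\item For each such $r$ there is a nonzero $P\in\ov k[z]$ such that $|f([\zeta])|_r=|f|_r$ whenever $P(\ov\zeta)\ne0$.
\item If $|f|_r$ is bounded along a sequence $r\to0$, then $f\in\R_L^{\inte}\otimes\A^{\inte}[1/p]$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Assume $f\neq 0$. Take the elements of $\Rt$ that converge on $(0,r]$, and complete their fraction field for $|\cdot|_r$. The residue field $\kappa$ contains $\ov k$. Since $|[\zeta_j]-[\ov\zeta_j]|_r<1$, the residue of $[\zeta]$ is $\ov\zeta$. After division by a coefficient of largest norm, $f$ reduces to a nonzero polynomial over $\kappa$. Expand it in a $\ov k$-basis of $\kappa$, and let $P$ be a nonzero component.

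(b) Let $(u_j)$ and $(u_j^*)$ be bases of $\R_L^{\inte}$ over $\R^{\inte}$, dual for the trace. Then $f=\sum u_jf_j$ with $f_j=\operatorname{Tr}(u_j^*f)\in\A$. The conjugate embeddings of $\R_L$ in $\Rt$ come from isometries of $\C_v$, so $|f_j|_r\le|u_j^*|_r|f|_r$ for small $r$. Letting $r\to0$ along the sequence bounds the coefficients of $f_j$.
\end{proof}

\section{Proof of Theorem \ref{thm:cone}}\label{sec:cone}

A Frobenius-fixed vector over the perfection must fail to be a horizontal section at some finite $p$-adic precision. We record the first failure as a differential form. The splitting of the slope filtration over the perfection was used in a related way by D'Addezio and van Hoften \cite{DvH} to compute local monodromy.

Let $U=\Spec R$ be small, and let $M^\circ$ be a free $\nabla$-stable $\wh R$-lattice in the module $M$ of $\M$. Let $R_\infty$ be the coordinate ring of a universal pro-finite-\'etale cover of $U$, and let $\wh R_\infty$ be its $p$-adically complete lift. The Frobenius lift gives a $\sigma$-equivariant map $\wh R_\infty\to W(R_\infty^{\perf})$, which is injective modulo every power of $p$. Put
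\[\Lambda=\{b\in M^\circ\otimes W(R_\infty^{\perf}):\phi b=b\}.\]
Over $R_\infty^{\perf}$ the slope filtration splits, $\M^0$ is trivial, and $\M^\pm$ have no nonzero fixed vectors. Hence $\Lambda$ is a finite free $\Z_p$-module, and $\Lambda[1/p]$ maps isomorphically onto the $\phi$-fixed vectors at every geometric point of $\Spec R_\infty$.

No nonzero $b\in\Lambda$ is a horizontal element of $M^\circ\otimes\wh R_\infty$. Indeed, such elements span a subrepresentation $\Lambda'\subseteq\Lambda[1/p]$ of $\pi_1(U)$. If $\Lambda'\neq0$, the map $(\Lambda'\otimes\wh R_\infty)^{\pi_1(U)}\to M$ is a nonzero morphism from a unit-root $F$-isocrystal. Its image contradicts Corollary \ref{cor:ms}.

Let $b\in\Lambda-p\Lambda$. By the last paragraph there is a largest $m\ge0$ for which some $e\in M^\circ\otimes\wh R_\infty$ satisfies $e\equiv b$ and $\nabla e\equiv0$ modulo $p^m$. Write
\[b=e+p^m\beta,\qquad\nabla e=p^m\omega,\]
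and let $\ov\beta$ and $\ov\omega$ be the reductions modulo $p$. Using a basis of $M^\circ$, we define a nonzero $1$-form $\eta_b$ on $\Spec R_\infty$.

\emph{Case 1: some coordinate of $\ov\beta$ is not in $R_\infty$.} Write it as $u^{1/p^j}$, where $j\ge1$ and $u\in R_\infty$ is not a $p$th power. Put $\eta_b=du$.

\emph{Case 2: all coordinates of $\ov\beta$ are in $R_\infty$.} Changing $e$ by a multiple of $p^m$, we may assume $\ov\beta=0$. Then $\ov\omega\ne0$, since $m$ is maximal. Let $\eta_b$ be a nonzero coordinate of $\ov\omega$.

The same $m$, $e$ and $\eta_b$ serve for every element of $b+p^{m+1}\Lambda$. Since $\Lambda-p\Lambda$ is compact, finitely many forms $\eta_b$ suffice. They are defined on one connected finite \'etale cover $U_1\to U$. Let $\Theta$ be the union of $T\Sc|_{\Sc-U}$ and the images of their zero loci under the finite map $TU_1\to TU$. This is a proper closed cone.

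Now let $b_\Omega$ be a nonzero Tate section at $g\in U(\Omega)$. We may assume that $\Omega$ is separably closed, and extend $g$ to a map $R_\infty\to\Omega$. Choose a lift $g_1\colon\wh R_\infty\to\O_\Omega\subseteq W(\ov\Omega)$. Let $g_2$ be the $\sigma$-equivariant lift $\wh R_\infty\to W(R_\infty^{\perf})\to W(\ov\Omega)$. The Taylor isomorphism $T$ from $g_1$ to $g_2$ preserves the lattices and is the identity modulo $p$. The vector $T(b_\Omega)$ is fixed by $\phi$. So, after scaling $b_\Omega$, it is the image of some $b\in\Lambda-p\Lambda$.

Take $m$, $e$, $\beta$ and $\omega$ as above for this $b$. For $I\neq0$ we have $\nabla^Ie\equiv0\pmod{p^m}$ and $h^I/I!\equiv0\pmod p$. Thus \eqref{eq:taylor} gives $T(e\otimes1)\equiv e\otimes1\pmod{p^{m+1}}$. It follows that
\[b_\Omega=e\otimes1+p^m\beta_\Omega,\qquad\beta_\Omega\in M^\circ\otimes_{g_1}\O_\Omega,\qquad\ov\beta_\Omega=g(\ov\beta).\]
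In Case 1, this shows that $g(u)^{1/p^j}\in\Omega$, so $g^*du=0$. In Case 2, it shows that $0=\nabla b_\Omega\equiv p^mg_1^*\omega\pmod{p^{m+1}}$. In both cases $g^*\eta_b=0$. Hence $dg(\partial)\in\Theta(\Omega)$ for every $\partial$. \qed

\section{Proof of Theorem \ref{thm:iso}}\label{sec:dense}

Let $U\subseteq\Sc$ be small. The points of $U_K$ that are separable over $K$ are dense in $S(\C_v)$. Fix such a point $x_0$. It is enough to show that every neighborhood of $x_0$ contains a nonempty open set that misses $E(\M)$.

Replace $k$ by $\ov k$, and $K$ by a finite separable extension of $K\ov k$ in $\C_v$ over which $x_0$ is rational. Let $t\in K$ be a uniformizer at $v$. After this base change, choose a connected affine open neighborhood $\Spec R$ of $x_0$, \'etale over $U_{\ov k}$, with \'etale coordinates $t,y_1,\dots,y_n$ such that $y_j(x_0)=0$. We use the Frobenius lift attached to these coordinates. Let $d$ be the rank of $\M$.

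\begin{lem}\label{lem:basis}
For some $\nu\ge1$, the module of $\M$ over $R^\dagger[1/p]$ has a basis in which the matrix of $\phi^\nu$ is
\[\Phi=\begin{pmatrix}\Phi_{11}&\Phi_{12}\\ \Phi_{21}&\Phi_{22}\end{pmatrix},\]
where $\Phi_{11}$ is invertible, the matrices $\Phi_{11}^{-1}$, $\Phi_{12}$, $\Phi_{21}$ have entries in $pR^\dagger$, and $\Phi_{22}$ has entries in $R^\dagger$.
\end{lem}

\begin{proof}
First work over $\wh R[1/p]$. Lift bases of $\M^-$, of the unit-root lattice in $\M^0$, and of $\M^+$. The matrix of $\phi^\nu$ is block upper triangular, and its middle diagonal block is integral. The $p$-adic norm can be computed at a geometric generic point, where the Dieudonn\'e--Manin classification applies. So for large $\nu$ the last diagonal block and the inverse of the first are divisible by $p$. Multiplying the second and third groups of basis vectors by $p^m$ and $p^{2m}$, with $m$ large, makes the off-diagonal blocks divisible by $p$. Take $\Phi_{11}$ to be the block of $\M^-$.

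These conditions are $p$-adically open, so we may replace the basis vectors by nearby vectors defined over $R^\dagger[1/p]$. By faithful flatness they form a basis over $R^\dagger[1/p]$, and $\Phi_{11}$ is invertible over that ring.
\end{proof}

For large $N$, the inverse function theorem identifies a neighborhood of $x_0$ with the polydisc $y=t^N\zeta$, $\zeta\in\O_{\C_v}^n$. These neighborhoods shrink to $x_0$ as $N$ grows. The corresponding map $R\to\ov k((t))\langle z\rangle$ lifts to
\[R^\dagger\to\A^{\inte},\qquad t\mapsto t,\quad y_j\mapsto t^Nz_j.\]
By uniqueness the lift commutes with $\sigma$. Pulling back $\M$, we obtain a $(\phi,\nabla)$-module $M=\A^d$ whose defining matrices have entries in $\A^{\inte}[1/p]$. Let $M_0=\R^d$ be its restriction to $z=0$. The next lemma is a form of Dwork's trick.

\begin{lem}\label{lem:dwork}
For all large $N$, there is a matrix $Y\in\mathrm{GL}_d(\A)$ with $Y(0)=1$ that defines an isomorphism $M_0\otimes_\R\A\to M$ of $(\phi,\nabla)$-modules.
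\end{lem}

\begin{proof}
Start with any admissible $N$. Let $Y=\sum Y_Iz^I$ be the formal fundamental solution of the connection in the $z$-directions with $Y(0)=1$. By uniqueness of formal solutions, $Y$ also intertwines the Frobenius structures and the connections in the $t$-direction. In particular
\begin{equation}\label{eq:dwork}
Y=\Phi\,\sigma^\nu(Y)\,\Phi(0)^{-1}.
\end{equation}
Put $Q=p^\nu$, and choose $r_0$ so that $\Phi^{\pm1}$ and the connection matrices converge for $0<r\le r_0$. The recursion for the Taylor coefficients gives a constant $c_1$ with $|Y_I|_r\le c_1^{|I|}$ for $r\in[r_0/Q,r_0]$. Increasing $N$ by $N'$ multiplies $Y_I$ by $t^{N'|I|}$. So for all large $N$ we have $|Y_I|_r\le p^{-|I|}$ on this interval, and $Y$ and $Y^{-1}$ converge there. By \eqref{eq:dwork}, convergence at $r$ implies convergence at $r/Q$. Hence both converge for $0<r\le r_0$.
\end{proof}

Fix such an $N$. Define
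\[V=\bigcup_L\{a\in M_0\otimes\R_L:\nabla a=0,\ \phi a=a\},\]
where $L$ runs over the finite extensions of $\ov k((t))$ in $\C_v$. For each $L$ the horizontal vectors have dimension at most $d$ over $W[1/p]$, so those fixed by $\phi$ have dimension at most $d$ over $\Q_p$. The union is directed, so $\dim_{\Q_p}V\le d$. The identity $a=\phi^ma$ shows that each $a\in V$ is defined over a separable extension. Thus $V\subseteq\R_{L_0}^d$ for one finite separable extension $L_0$.

For $a\in V$ put $w_a=Ya\in\A_{L_0}^d$. This vector is horizontal and fixed by $\phi$. Choose $r_0$ so that $Y^{\pm1}$, $\Phi$ and a basis of $V$ converge for $0<r\le r_0$. By \eqref{eq:convex} we may also assume that, for these $r$,
\begin{equation}\label{eq:bounds}
|\Phi_{11}^{-1}|_r,\ |\Phi_{12}|_r,\ |\Phi_{21}|_r\le p^{-1/2},\qquad|\Phi_{22}|_r\le p^{cr}\le p^{1/4},
\end{equation}
with $c\geq0$. The same bounds hold after evaluation at any $[\zeta]$.

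The relation between slopes and growth of solutions is classical; see \cite{dJ,ChT}. We need a version that is uniform in $\zeta$, in which unboundedness can be seen at a single radius.

\begin{lem}\label{lem:dichotomy}
Let $w$ be $w_a$ or $w_a([\zeta])$, and write $w=(w',w'')$ according to the blocks of $\Phi$.
\begin{enumerate}[(a)]
\item If $|w'|_r>|w''|_r$ for some $r\le r_0$, then $|w|_{r/Q^j}\to\infty$ as $j\to\infty$.
\item Otherwise $|w|_{r_0/Q^j}\le p^{cr_0}|w|_{r_0}$ for all $j\geq0$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $w=\Phi\sigma^\nu(w)$, with $\Phi$ evaluated at $[\zeta]$ in the second case, and $|\sigma^\nu f|_{r/Q}=|f|_r$. If $|w'|_r>|w''|_r$, then \eqref{eq:bounds} gives
\[|\Phi_{11}\sigma^\nu w'|_{r/Q}\ge p^{1/2}|w'|_r>|\Phi_{12}\sigma^\nu w''|_{r/Q},\qquad|w''|_{r/Q}\le p^{1/4}|w'|_r.\]
So $|w'|_{r/Q}\ge p^{1/2}|w'|_r>|w''|_{r/Q}$, and (a) follows by induction. In case (b) we have $|w|_{r/Q}=|w''|_{r/Q}\le p^{cr/Q}|w|_r$ for every $r\le r_0$. Multiply these inequalities and use $\sum_{j\ge1}Q^{-j}\le1$.
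\end{proof}

\begin{claim}\label{claim:special}
If the point with coordinates $\zeta$ lies in $E(\M)$, then $w_a([\zeta])$ is bounded for some nonzero $a\in V$.
\end{claim}

Choose a finite extension $L=\ov k((s))$ of $\ov k((t))$ over which the point is defined and has a nonzero Tate section $b$. Lift $\zeta$ to $\wt\zeta\in W[[s]]^n\subseteq(\R_L^{\inte})^n$, and pull back $M$ along $z\mapsto\wt\zeta$. By local full faithfulness, $b$ has entries in $\R_L^{\inte}[1/p]$. By Lemma \ref{lem:dwork}, the vector $a=Y(\wt\zeta)^{-1}b$ is a nonzero horizontal element of $M_0\otimes\R_L$.

We compare the lifts $\wt\zeta$ and $[\zeta]$. Put $G_I=(\partial_z^IY)Y^{-1}/I!$. This is a polynomial in the connection matrices and their derivatives, so its entries lie in $\A^{\inte}[1/p]$. Since the isocrystal is convergent, $|G_I|_0=O(p^{|I|/4})$. Also $|G_I|_{r_0}\le|Y|_{r_0}|Y^{-1}|_{r_0}$. By convexity, $|G_I|_r=O(p^{|I|/4})$ uniformly for $0\le r\le r_0$. The difference $h=[\zeta]-\wt\zeta$ has entries in $p\Rt^{\inte}$, so $|h|_r\le p^{-1/2}$ for small $r\ge0$. Thus the series
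\[T=\sum_IG_I(\wt\zeta)\,h^I\]
converges uniformly for all small $r\ge0$, and its sum is bounded. As a $p$-adic sum, it is the matrix of the Taylor isomorphism from $\wt\zeta$ to $[\zeta]$. As a sum in $\Rt$, it is $Y([\zeta])Y(\wt\zeta)^{-1}$.

Hence $Y([\zeta])a=Tb$ is bounded and fixed by $\phi$. Evaluation at $[\zeta]$ commutes with $\sigma$, so $Y([\zeta])$ intertwines the Frobenius structures. Therefore $\phi a=a$ and $a\in V$. This proves Claim \ref{claim:special}.

\begin{claim}\label{claim:generic}
For each nonzero $a\in V$ there is an $r\le r_0$ with $|w_a'|_r>|w_a''|_r$.
\end{claim}

Suppose not. By Lemmas \ref{lem:dichotomy}(b) and \ref{lem:gauss}(b), the entries of $w_a$ lie in $\R_{L_0}^{\inte}\otimes\A^{\inte}[1/p]$. Consider the field
\[\Omega=L_0\otimes_{\ov k((t))}\ov k(z)((t)),\]
which has $p$-basis $t,z_1,\dots,z_n$. The ring $\R_{L_0}^{\inte}\otimes\A^{\inte}$ embeds in a Cohen ring of $\Omega$, compatibly with $\sigma$ and the derivations. So $w_a$ is a nonzero Tate section at the point $g\in\Sc(\Omega)$ given by $y=t^Nz$. This point lies over the generic point of $\Sc$, and the vectors $dg(\partial_t),dg(\partial_{z_1}),\dots,dg(\partial_{z_n})$ span the tangent space. Some $\Omega$-linear combination of them therefore lies outside $\Theta$. This contradicts Theorem \ref{thm:cone} and proves Claim \ref{claim:generic}.

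We finish with a compactness argument, as in \cite{MP,Chr}. Let $\Sigma\subseteq V$ be the set of primitive vectors of a $\Z_p$-lattice. For $a\in\Sigma$, take $r$ as in Claim \ref{claim:generic}. Apply Lemma \ref{lem:gauss}(a) to an entry of $w_a'$ of largest norm, obtaining a nonzero polynomial $P_a$. The set of $a_1\in\Sigma$ with $|w_{a_1}-w_a|_r<|w_a|_r$ is an open neighborhood of $a$. For $a_1$ in this neighborhood and $P_a(\ov\zeta)\ne0$, we have
\[|w_{a_1}'([\zeta])|_r=|w_a|_r>|w_{a_1}''([\zeta])|_r.\]
So $w_{a_1}([\zeta])$ is unbounded, by Lemma \ref{lem:dichotomy}(a).

Finitely many of these neighborhoods cover $\Sigma$. Let $P$ be the product of the corresponding polynomials. If $P(\ov\zeta)\ne0$, then $w_a([\zeta])$ is unbounded for every nonzero $a\in V$. By Claim \ref{claim:special}, the nonempty open subset $\{P(\ov\zeta)\ne0\}$ of the polydisc misses $E(\M)$. Since $N$ may be taken arbitrarily large, Theorem \ref{thm:iso} follows. \qed

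\section{Reductions}\label{sec:reductions}

\subsection{From $\ell$-adic representations to isocrystals}

Let $\Sc$ be a smooth connected variety over a finite field $k$, and let $\rho$ be geometrically semisimple. Call a morphism $Z\to\Sc$ from a smooth connected $k$-curve \emph{exceptional} if $\rho(\pi_1(Z))$ is not open in $\rho(\pi_1(\Sc))$.

\begin{prop}\label{prop:reduce}
There are a connected finite \'etale cover $\Sc'\to\Sc$ and an object $\M$ on $\Sc'$ as in Setup \ref{set} with the following property. For each exceptional $Z\to\Sc$, some connected finite \'etale cover $Z'$ of $Z$ lifts to $\Sc'$, and $\M$ has a nonzero Tate section at the generic point of $Z'$.
\end{prop}

\begin{proof}
Let $\g$ be the Lie algebra of the image of the geometric fundamental group. The Zariski closure of this image has semisimple identity component \cite[1.3.9]{Del}. A linear Lie algebra and its algebraic hull have the same derived algebra, so $\g$ is semisimple. The group $\pi_1(\Sc)$ acts on $\g$ by conjugation. Let $G$ be the identity component of $\operatorname{Aut}(\g)$, and let $\Sc'$ be the cover defined by the inverse image of $G$. Then $\pi_1(\Sc')$ has Zariski dense image in $G$.

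Extend scalars to $\ov\Q_\ell$, and let $W_1,\dots,W_m$ be the nontrivial irreducible summands of the $G$-module $\End(\g)$. Each gives an irreducible lisse sheaf on $\Sc'$ with trivial determinant, so Theorem \ref{thm:comp} applies.

Each $W_j$ has a companion $\M_j$ with a negative generic slope. The argument is that of Koshikawa \cite{Kos}. Suppose there is no such companion. Since the slopes sum to zero, all generic slopes of all companions vanish. By Grothendieck's specialization theorem, the slopes then vanish at every point. So the Frobenius eigenvalues of $W_j$ are algebraic integers of bounded degree, all of whose conjugates have absolute value $1$. They are thus roots of unity of bounded order. By Chebotarev's theorem, the character of $W_j$ takes finitely many values on a Zariski dense subset of the connected group $G$. Then $W_j$ is trivial, a contradiction.

Put $\M=\bigoplus_j\M_j$ and forget the coefficients. By the remark after Theorem \ref{thm:comp}, this object satisfies Setup \ref{set}.

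Let $Z$ be exceptional. After passing to a cover, we may assume that it maps to $\Sc'$. Let $\h\subseteq\g$ be the Lie algebra of the image of its geometric fundamental group. Since $\pi_1(Z)$ has open image in $\Gal(\ov k/k)$, we have $\h\neq\g$. The sheaf defined by $\g$ is pure, so it is geometrically semisimple on $Z$ \cite[3.4.1]{Del}. As above, it follows that $\h$ is semisimple. In particular the Killing form of $\g$ is nondegenerate on $\h$.

The orthogonal projection onto $\h$ is an element of $\End(\g)$ fixed by $\pi_1(Z)$. If $\h$ is not an ideal, this element is not fixed by $G$, so it has a nonzero component in some $W_j$.

If $\h$ is an ideal, choose a simple ideal $\mathfrak s$ that commutes with it. Through the adjoint action, $\mathfrak s$ is one of the $W_j$. The geometric monodromy of $Z$ on $\mathfrak s$ is finite, so it is trivial on some finite \'etale cover $Z'$. The action of $\pi_1(Z')$ on $\mathfrak s$ is then topologically generated by a single element of $G$. Every element of $G$ fixes a nonzero vector in $\mathfrak s$, because centralizers in a simple group have dimension at least the rank.

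In both cases some $W_j$ has a nonzero section over a finite \'etale cover of $Z$. Now apply Lemma \ref{lem:transfer}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tangent}}

Apply Theorem \ref{thm:cone} to the object $\M$ of Proposition \ref{prop:reduce}. Let $\Theta$ be the union of the zero section and the image of the resulting cone under the finite map $T\Sc'\to T\Sc$. Every exceptional curve has its generic tangent vectors in $\Theta$, and hence all of its tangent vectors.

If $dg(TZ)\not\subseteq\Theta$, some tangent vector of $Z$ defined over a finite extension of $k$ maps outside $\Theta$. Choose a smooth connected curve in $Z$, over that extension, tangent to this vector. It is not exceptional, so its monodromy is open. The same then holds for $Z$. \qed

\subsection{Proof of Theorem \ref{thm:main}}

A point $x\in S(\ov K)$ spreads out to a morphism $Z\to\Sc$ from a smooth curve with function field $K(x)$. The absolute Galois group of $K(x)$ surjects onto $\pi_1(Z)$. So $x\in E(\rho)$ if and only if $Z$ is exceptional.

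(a) Take $\Sc'$ and $\M$ as in Proposition \ref{prop:reduce}, and let $S'$ be the generic fiber of $\Sc'$. Then $E(\rho)$ lies in the image of $E(\M)$, which is nowhere dense in $S'(\C_v)$ by Theorem \ref{thm:iso}. The map $S'(\C_v)\to S(\C_v)$ is a finite covering, so it takes nowhere dense sets to nowhere dense sets.

(b) Choose $m$ so that $L^{p^m}$ is the separable closure of $K_v$ in $L$. The $m$-fold relative Frobenius of $\Sc/C$ identifies fundamental groups and Tate loci. It also identifies $S(L)$ with $S^{(p^m)}(L^{p^m})$, preserving the topology and the null sets. So we may assume that $L$ is separable over $K_v$. If $t\in K$ is a uniformizer at $v$, then $t$ is a $p$-basis of $L$, and $\partial=d/dt$ is a continuous derivation of $L$.

A nowhere dense closed subvariety of $S$ gives a closed null set in $S(L)$. So we may shrink $\Sc$ and assume that it has \'etale coordinates $t,y_1,\dots,y_n$. The image in $T\mathbb A^{n+1}$ of the cone of Theorem \ref{thm:tangent} lies in the zero set of a nonzero polynomial that is homogeneous in the fiber coordinates. Setting $dt=1$ gives a nonzero polynomial $P$ over $k$ such that
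\[P(t,y,\partial y)=0\]
at every point of $E(\rho)\cap S(L)$. This equation defines a closed subset of $L^n$.

The substitution $y=\sum_{j=0}^{p-1}t^ju_j^p$, with $u_j\in L^n$, is an isomorphism $L^{\oplus np}\to L^{\oplus n}$ of locally compact groups. It turns the left side of the equation into a polynomial in the $u_j$. This polynomial is nonzero, since setting $u_j=0$ for $j\ge2$ gives $P(t,u_0^p+tu_1^p,u_1^p)$. So the solution set has Haar measure zero. As $y$ is \'etale on $S$, its inverse image in $S(L)$ is a closed null set, and it contains $E(\rho)\cap S(L)$. \qed

\end{document}
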